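\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\kg}{\mathfrak{k}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\pca}{\mathcal{P}}
\newcommand{\vca}{\mathcal{V}}
\newcommand{\lca}{\mathcal{L}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\pa}{\partial}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\title[Double products and holomorphic affine connections]{Double products and compact complex manifolds with affine connections but no locally homogeneous structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.} Primary: 53C56, 53B05; Secondary: 32J18, 53C30.}

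\begin{document}

\begin{abstract}
Starting from an affine action on $\CC^2$ and a theta function, we construct compact complex manifolds of every dimension $n\geq 6$ which carry a holomorphic affine connection, and even a holomorphic Riemannian metric, but are not locally modelled on any homogeneous complex manifold. In particular, neither they nor their finite covers admit a flat holomorphic Cartan geometry, whatever the model. We also exhibit, for $n\geq 5$, compact complex manifolds with a holomorphic affine connection and non-zero real first Chern class.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic affine connection on a complex manifold $M$ is a holomorphic connection on the tangent bundle $TM$. An example is the Levi-Civita connection of a holomorphic Riemannian metric, that is, of an everywhere non-degenerate holomorphic section of $S^2T^*M$. A {\em holomorphic locally homogeneous structure} on $M$ is a holomorphic atlas with values in a complex manifold $G/H$, on which a Lie group $G$ acts transitively by biholomorphisms, such that the changes of chart are locally given by elements of $G$. Every flat holomorphic Cartan geometry defines such a structure. The case $G/H=\CC^n$, with $G$ the affine group, corresponds to flat torsion-free connections.

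Few compact complex manifolds have a holomorphic affine connection, and the known classification results produce a locally homogeneous structure on them. Inoue, Kobayashi and Ochiai showed that a compact K\"ahler manifold with a holomorphic affine connection is finitely covered by a torus, and that a compact surface with such a connection also has a flat torsion-free one (\cite{IKO}). A compact threefold with a holomorphic Riemannian metric has, up to a finite cover, another one of constant curvature, by the uniformization theorem of Dumitrescu and Zeghib (\cite{DZ}). More recently, Biswas and Dumitrescu proved that a Vaisman Calabi-Yau manifold with a holomorphic affine connection is a Kodaira manifold (\cite{BD2}). The model cannot be fixed in advance. For instance, compact quotients of complex semisimple groups by lattices have no flat torsion-free holomorphic connection, but they are modelled on the group itself. It is observed in \cite{BDM} that all the known compact complex manifolds with a holomorphic Cartan geometry also have a flat one. This leads to the following uniformization problem:
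\begin{quote}
{\em If a compact complex manifold has a holomorphic affine connection, or even a holomorphic Riemannian metric, does some finite cover of it have a holomorphic locally homogeneous structure?}
\end{quote}

The problem differs from asking whether a {\em given} connection or metric is locally homogeneous (see \cite{Du} and \cite[Conjecture 1.1]{BD1}). Some elliptic surfaces carry connections which are not locally homogeneous (\cite{Du}), but by \cite{IKO} they carry flat ones as well. A negative answer requires an obstruction which comes from the complex structure alone and which applies to all models $G/H$ at once.

Our aim is to show that the answer is negative in every dimension $n\geq 6$, both for connections and for metrics (Theorem \ref{main}). Like Andrada and Dotti \cite{AD}, we double a symplectic vector space $V$ endowed with a compatible affine structure. The double $V\oplus V$ has a flat hypersymplectic metric, on which the affine data act by unipotent isometries. This metric has one more isometry, $(u,u')\mapsto(u,u'+u)$. We shall see that, after adding two coordinates, this map can be twisted by an arbitrary function of $u$ and still preserve a metric. With a theta function $\Theta(z,w)$ we obtain compact quotients $X_s$ of $\CC^6$, $s\in\CC$, with the metrics
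\[ g_s=\dif z\,\dif b-\dif w\,\dif a+\dif y\,\bigl(\dif x-s\,\Theta_z\,\dif a-s\,\Theta_w\,\dif b\bigr). \]
The metric $g_0$ is flat. For $s\neq0$, however, $X_s$ has no holomorphic locally homogeneous structure, and no holomorphic affine connection on $X_s$ is locally homogeneous on any open set. In particular the conjecture in \cite{BD1} fails for every metric on $X_s$.

The remaining ingredients of the construction are classical. They are the affine structure of primary Kodaira surfaces (\cite{Ko}), torus bundles with hyperbolic monodromy as in \cite{Na}, and the variation of the complex structure of a torus over a compact base, which goes back to \cite{Bl}.

The paper is organized in the following way. In \S2 we define a family of groups acting on $\CC^6$ with compact quotients $X_s$, and in \S3 we show that they preserve the metrics $g_s$. In \S4 we prove that, for $s\neq 0$, a finite-dimensional Lie algebra of vector fields which is invariant by the group has no open orbit, and we deduce the main result. In \S5 we consider the other possible meaning of flatness, where torsion is allowed. We give examples in dimension $n\geq5$ with a holomorphic affine connection whose tangent bundle has no flat connection at all. Some questions are collected in \S6.

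\section{A group action on $\CC^6$}

In this section we attach a family of compact complex manifolds to the simplest non-trivial affine-symplectic data. We first review the notions we need from \cite{AD}, working over $\CC$.

Let $(V,\omega)$ be a symplectic vector space. An affine structure compatible with $\omega$ is a symmetric bilinear map $\nabla:V\times V\to V$ such that the operators $\nabla_v$ commute and belong to $\mathfrak{sp}(V,\omega)$. Then $\nabla_v\nabla_{v'}=0$ (\cite[\S2]{AD}), so that $\Id+\nabla_v$ is symplectic. The double $V\oplus V$ carries the flat metric $\omega(\dif u,\dif u')$ and the endomorphisms
\[ J(u,u')=(-u',u),\qquad E(u,u')=(u,-u'). \]
The maps $\Id+\nabla_v$, acting on both summands, are isometries. They commute with the isometry
\begin{equation}\label{shear}
\Id+\tfrac12(J+JE):\ (u,u')\longmapsto(u,u'+u).
\end{equation}

We take $V=\CC^2$ with $\omega=e^1\wedge e^2$ and $\nabla_{e_1}e_1=e_2$, the other products of basis vectors being zero. We write $u=(z,w)$ and $u'=(a,b)$, so that $(\Id+\nabla_{e_1})(z,w)=(z,w+z)$. Let
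\[ q=\frac{3-\sqrt5}{2},\qquad \tau=\frac{\log q}{2\pi i},\qquad L=\ZZ+\tau\ZZ. \]
Then $\im\tau>0$ and $e^{2\pi i\tau}=q$. Since $q$ and $q^{-1}$ are the roots of $X^2-3X+1$, the lattice
\[ \Lambda=\{(j+kq,\,j+kq^{-1}):\ j,k\in\ZZ[i]\}\subset\CC^2 \]
is mapped onto itself by $A=\operatorname{diag}(q,q^{-1})$. Consider the entire functions
\[ \theta(z)=\sum_{k\in\ZZ}q^{k(k-1)/2}e^{2\pi ikz},\qquad \Theta(z,w)=e^{2\pi iw}\,\theta(z). \]
One has $\theta(z+1)=\theta(z)$ and $\theta(z+\tau)=e^{-2\pi iz}\theta(z)$. Hence $\Theta$ is $\ZZ^2$-periodic and
\begin{equation}\label{theta}
\Theta(z+\tau,w+z)=\Theta(z,w),\qquad \Theta(z,w+\tau)=q\,\Theta(z,w).
\end{equation}

On $\CC^6=V\oplus V\oplus\CC^2$ we use the coordinates $(z,w,a,b,x,y)$. Let $\Delta$ be the group of translations by elements of $\ZZ^2\times L^2\times\Lambda$. For $s\in\CC$, let $\Gamma_s$ be the group generated by $\Delta$ and the biholomorphisms
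\begin{align*}
\sigma(z,w,a,b,x,y)&=(z+\tau,\ w+z,\ a,\ b+a,\ x,\ y),\\
\delta(z,w,a,b,x,y)&=\bigl(z,\ w+\tau,\ a+z,\ b+w,\ q(x+s\Theta(z,w)),\ q^{-1}y\bigr).
\end{align*}
On $V\oplus V$, the linear part of $\sigma$ is $\Id+\nabla_{e_1}$ and that of $\delta$ is \eqref{shear}.

\begin{thm}\label{group}
The group $\Gamma_s$ is solvable and acts freely and properly discontinuously on $\CC^6$, with compact quotient $X_s$. The manifolds $X_s$, $s\in\CC$, form a holomorphic family, and the coordinate $z$ induces a holomorphic submersion $X_s\to\CC/L$.
\end{thm}

\begin{proof}
Since $\Theta$ is $\ZZ^2$-periodic, $\sigma$ and $\delta$ normalize $\Delta$. They act on it by the automorphisms
\begin{equation}\label{conj}
\begin{aligned}
\sigma_*(j,k,l_1,l_2,\lambda)&=(j,\,k+j,\,l_1,\,l_2+l_1,\,\lambda),\\
\delta_*(j,k,l_1,l_2,\lambda)&=(j,\,k,\,l_1+j,\,l_2+k,\,A\lambda).
\end{aligned}
\end{equation}
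By \eqref{theta}, $\delta\sigma$ is $\sigma\delta$ followed by the translation $a\mapsto a+\tau$, which lies in $\Delta$. Thus $\Gamma_s/\Delta$ is abelian, and $\Gamma_s$ is solvable.

Put $\alpha=\im z/\im\tau$ and $\beta=\im w/\im\tau$. The map
\[ h:\CC^6/\Delta\longrightarrow\RR^2,\qquad h=\bigl(\alpha,\ \beta-\tfrac12\alpha(\alpha-1)\bigr) \]
is proper, and it satisfies $h\circ\sigma=h+(1,0)$ and $h\circ\delta=h+(0,1)$. Therefore $\Gamma_s/\Delta\cong\ZZ^2$ acts freely and properly discontinuously on $\CC^6/\Delta$, and every orbit meets the compact set $h^{-1}([0,1]^2)$. As $h$ does not depend on $s$, the same argument on $\CC^6\times\CC$ shows that the $X_s$ are the fibres of a proper holomorphic submersion onto $\CC$. Finally, $\Gamma_s$ changes $z$ only by elements of $L$.
\end{proof}

For later use we note that \eqref{theta} gives, by induction on $d\geq1$,
\begin{equation}\label{power}
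\delta^d(z,w,a,b,x,y)=\Bigl(z,\ w+d\tau,\ a+dz,\ b+dw+\tbinom d2\tau,\ q^d(x+ds\Theta),\ q^{-d}y\Bigr).
\end{equation}

\begin{rem}
The quotient of $V$ by the induced action of $\Gamma_s$ is a primary Kodaira surface, and $X_s$ is fibred over it in complex tori of dimension $4$.
\end{rem}

\section{Invariant metrics on $\CC^6$}

We now show that $\Gamma_s$ preserves a holomorphic Riemannian metric. The computation is valid for any symplectic vector space $(V,\omega)$ and any holomorphic function $F$ on $V$. On $V\oplus V\oplus\CC^2$ we define
\[ \psi_F=\sum_j\frac{\pa F}{\pa u_j}(u)\,\dif u'_j,\qquad g_F=\omega(\dif u,\dif u')+\dif y\,(\dif x-\psi_F), \]
where products of $1$-forms are symmetric. The forms $\dif u_j$, $\dif u'_j$, $\dif x-\psi_F$, $\dif y$ are a coframe, so $g_F$ is non-degenerate.

\begin{prop}\label{isom}
The following maps are isometries of $g_F$:
\begin{enumerate}
\item[(i)] the translations in the variables $(u',x,y)$;
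\item[(ii)] $(u,u',x,y)\mapsto(Bu+c,\,Bu',\,\lambda x,\,\lambda^{-1}y)$, where $B\in\operatorname{Sp}(V,\omega)$, $c\in V$ and $\lambda\in\CC^*$ satisfy $F(Bu+c)=\lambda F(u)$ for all $u$;
\item[(iii)] $(u,u',x,y)\mapsto(u,\,u'+u,\,x+F(u),\,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
All these maps preserve $\omega(\dif u,\dif u')$. The coefficients of $g_F$ depend only on $u$, which gives (i). In (ii), differentiating the hypothesis we get $(\dif F)_{Bu+c}\circ B=\lambda(\dif F)_u$. Hence $\dif x-\psi_F$ is multiplied by $\lambda$, while $\dif y$ is multiplied by $\lambda^{-1}$. The map in (iii) adds $\dif F$ both to $\dif x$ and to $\psi_F$.
\end{proof}

Let $F=s\Theta$, so that $g_F$ is the metric $g_s$ of the introduction. By \eqref{theta}, the map $\sigma$ and the translations by $\ZZ^2\subset V$ are of type (ii) with $\lambda=1$. The map $\delta$ is the one in (iii), followed by the map of type (ii) with $B=\Id$, $c=\tau e_2$ and $\lambda=q$. This proves the following result.

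\begin{thm}\label{metric}
For every $s\in\CC$, $g_s$ induces a holomorphic Riemannian metric on $X_s$. In particular, $X_s$ has a torsion-free holomorphic affine connection. The metric on $X_0$ is flat.
\end{thm}

The flows of the vector fields
\begin{equation}\label{fields}
\eta=z\,\pa_a+w\,\pa_b+s\Theta\,\pa_x,\qquad \zeta=\pa_w+2\pi i\,(x\,\pa_x-y\,\pa_y)
\end{equation}
will play a central role. Since $\Theta_w=2\pi i\,\Theta$, we have
\begin{equation}\label{heis}
[\zeta,\eta]=\pa_b,\qquad [\zeta,\pa_b]=[\eta,\pa_b]=0.
\end{equation}
For an integer $d\geq 1$, the map $\exp(d\zeta)$ is the translation $w\mapsto w+d$, and \eqref{power} reads
\begin{equation}\label{factor}
\delta^d=\exp(d\tau\zeta)\circ\exp(\eta_d),\qquad \eta_d=d\,\eta+\tbinom d2\tau\,\pa_b.
\end{equation}

\section{Geometric structures on the quotients}

A locally homogeneous structure on a manifold gives, on its universal cover, a transitive finite-dimensional Lie algebra of vector fields which is invariant by the deck transformations. We will prove that there is no such algebra for $\Gamma_s$, $s\neq0$. First we show that an invariant algebra is normalized by $\pa_a,\pa_b,\pa_x$ and $\eta$. Then we show that no finite-dimensional Lie algebra containing these four fields is transitive.

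In order to treat products and finite covers at the same time, we fix a domain $U\subset\CC^m$, $m\geq0$, with coordinates $t=(t_1,\ldots,t_m)$. We let $\Gamma_s$ act on $\CC^6\times U$ through the first factor, and we fix a subgroup $\Gamma'\subset\Gamma_s$ of finite index.

\subsection{Invariant spaces of functions}

We begin with a standard consequence of Liouville's theorem.

\begin{lem}\label{liouville}
Let $\Pi\subset\CC^k$ be a lattice of rank $2k$ and $\Omega$ a complex manifold. Let $W$ be a finite-dimensional space of holomorphic functions on $\CC^k\times\Omega$, invariant by the translations in $\Pi$. Then every element of $W$ is a finite sum of functions $e^{\mu(v)}P$, where $\mu$ is a linear form on $\CC^k$ and $P$ is a polynomial in $v\in\CC^k$ with coefficients in $\mathcal O(\Omega)$. If $\Pi$ acts unipotently on $W$, only $\mu=0$ occurs.
\end{lem}

\begin{proof}
As $\Pi$ is abelian, we may assume that each $\gamma\in\Pi$ has a single eigenvalue $\chi(\gamma)$ on $W$. The homomorphism $\log|\chi|$ is the restriction to $\Pi$ of the real part of a complex linear form $\mu$, and $\mu=0$ in the unipotent case. After multiplying $W$ by $e^{-\mu}$ we have $|\chi|=1$. The norm of the matrix of $\gamma$ on $W$ is then $O(|\gamma|^{\dim W})$. Since $\Pi$ has a compact fundamental domain, each element of $W$ is $O(|v|^{\dim W})$ for every fixed point of $\Omega$. It is therefore a polynomial in $v$ of degree at most $\dim W$, and its Taylor coefficients are holomorphic on $\Omega$.
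\end{proof}

Let $\pca_0$ be the ring of finite sums of functions $c(z,t)\,w^je^{\mu w}$, with $c$ holomorphic on $\CC\times U$, $j\geq0$ and $\mu\in\CC$. Let
\[ \pca=\pca_0[a,b,x,y], \]
graded by the total degree in $a,b,x,y$. Note that $\Theta\in\pca_0$. Hence $\pca$ is stable under $\delta^*$, and it is also stable under partial derivatives.

\begin{prop}\label{functions}
Every finite-dimensional $\Gamma'$-invariant space $W$ of holomorphic functions on $\CC^6\times U$ is contained in $\pca$.
\end{prop}

\begin{proof}
The Zariski closure of the image of $\Gamma'$ in $\operatorname{GL}(W)$ is solvable, and by the Lie-Kolchin theorem its identity component is triangular in some basis. Passing to a subgroup of finite index, we may thus assume that the commutator subgroup $[\Gamma',\Gamma']$ acts unipotently on $W$. Choose $d\geq1$ such that $\gamma^d\in\Gamma'$ for all $\gamma\in\Gamma_s$.

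By \eqref{conj}, the commutators of $\sigma^d$ and $\delta^d$ with elements of $d\Delta$ include the translations of $(x,y)$ by $d(A^d-\Id)\Lambda$, those of $b$ by $d^2L$, and that of $a$ by $d^2$. By \eqref{power}, $\delta^d\sigma^d$ is $\sigma^d\delta^d$ followed by an element of $\Delta$ which fixes $z,w,x,y$ and translates $a$ by $d^2\tau$. Together these translations generate a lattice of rank $8$ in the variables $(a,b,x,y)$, which acts unipotently on $W$. By Lemma \ref{liouville}, every $f\in W$ is a polynomial in $a,b,x,y$ whose coefficients are holomorphic functions of $(z,w,t)$.

Write $f=\sum_j f_j$, with $f_j$ homogeneous of degree $j$. We prove that $f_k\in\pca$ by descending induction on $k$, so we assume that $f_j\in\pca$ for $j>k$. Let $S_\nu$ denote the operator induced by $w\mapsto w+\nu$. Choose a non-zero polynomial $p$ such that $p(S_d)$ and $p((\delta^d)^*)$ vanish on $W$. Then
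\begin{equation}\label{induction}
p((\delta^d)^*)\sum_{j\leq k}f_j=-\,p((\delta^d)^*)\sum_{j>k}f_j\ \in\ \pca.
\end{equation}
Let $c(z,w,t)$ be the coefficient in $f$ of a monomial $a^{k_1}b^{k_2}x^{k_3}y^{k_4}$ of degree $k$. By \eqref{power}, the coefficient of this monomial on the left hand side of \eqref{induction} is $p(q^{d(k_3-k_4)}S_{d\tau})\,c$, and so this function lies in $\pca_0$. Every element of $\pca_0$ is annihilated by a non-zero polynomial in $S_{d\tau}$, hence the same is true of $c$. Moreover $p(S_d)\,c=0$. It follows that the translates of $c$ in the variable $w$ by the lattice $dL$ span a finite-dimensional space. Lemma \ref{liouville} now gives $c\in\pca_0$.
\end{proof}

\subsection{Invariant Lie algebras of vector fields}

The next step passes from the discrete group to vector fields by means of the Jordan decomposition. It is in the spirit of the Zariski closure arguments of \cite{Gr}.

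\begin{prop}\label{normal}
Let $\kg$ be a finite-dimensional $\Gamma'$-invariant complex vector space of holomorphic vector fields on $\CC^6\times U$. Then $\kg$ is invariant under the brackets with $\pa_a,\pa_b,\pa_x,\pa_y$ and $\eta$.
\end{prop}

\begin{proof}
Let $\vca$ be the Lie algebra of vector fields with coefficients in $\pca$. The span $W_0$ of $1$, $\Theta$ and the coordinate functions is $\Gamma_s$-invariant. Hence the functions $\xi(f)$, with $\xi\in\kg$ and $f\in W_0$, span a finite-dimensional $\Gamma'$-invariant space. By Proposition \ref{functions}, $\kg\subset\vca$.

We grade $\vca$ by giving degree $-1$ to $\pa_a,\pa_b,\pa_x,\pa_y$ and degree $0$ to the other coordinate fields. All degrees are at least $-1$. The field $\zeta$ has degree $0$, and $\eta$ has degree $-1$. If $\xi$ has degree $-1$, then $\ad\xi$ lowers degrees and is locally nilpotent on $\vca$.

We use two facts from linear algebra, concerning operators on $\vca$.
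\begin{enumerate}
\item[(a)] If $N$ is locally nilpotent, then $\kg$ is invariant by $e^N$ if and only if it is invariant by $N$. Indeed, the exponential and logarithm series are finite on each vector.
\item[(b)] Let $S$ be invertible and diagonalizable, let $R$ be locally unipotent, and assume $RS=SR$. If $\kg$ is invariant by $RS$, then it is invariant by $S$ and by $R$. Indeed, the eigenspaces of $S$ are the generalized eigenspaces of $RS$, and $\kg$ is the sum of its intersections with them.
\end{enumerate}

Choose $d\geq1$ with $\gamma^d\in\Gamma'$ for all $\gamma\in\Gamma_s$. The translation by $v\in d(L^2\times\Lambda)$ acts on $\vca$ by $e^{\ad\pa_v}$, where $\pa_v$ is the corresponding constant field. These vectors $v$ span $\CC^4$, so (a) proves the assertion for $\pa_a,\pa_b,\pa_x,\pa_y$.

It is clear from \eqref{fields} and the definition of $\pca$ that each element of $\vca$ lies in a finite-dimensional subspace invariant by $\ad\zeta$. Thus there is a Jordan decomposition $\ad\zeta=D+N$, with $D$ diagonalizable, $N$ locally nilpotent and $DN=ND$. Both $D$ and $N$ preserve degrees. The element $\exp(d\zeta)$ of $\Gamma'$ acts on $\vca$ by $e^{dN}e^{dD}$. By (b) and (a),
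\begin{equation}\label{N}
N\kg\subset\kg.
\end{equation}
Next, according to \eqref{factor},
\[ (\delta^d)^*=R\,e^{d\tau D},\qquad\text{where}\quad R=e^{\ad\eta_d}\,e^{d\tau N}. \]
By \eqref{heis} we have $(\ad\zeta)^2\eta_d=0$. Since $\ad\zeta$ is a derivation, $\ad\eta_d$ preserves each generalized eigenspace of $\ad\zeta$, that is, it commutes with $D$. Hence $R$ commutes with $e^{d\tau D}$. Furthermore, $R-\Id$ is the sum of the locally nilpotent operator $e^{d\tau N}-\Id$, which preserves degrees, and of an operator which lowers degrees. A power of $R-\Id$ therefore lowers the top degree of any given element, and so $R$ is locally unipotent.

By (b), $R$ preserves $\kg$. By \eqref{N}, so does $e^{\ad\eta_d}=Re^{-d\tau N}$, and by (a) so does $\ad\eta_d$. As $\ad\pa_b$ preserves $\kg$, we conclude that $[\eta,\kg]\subset\kg$.
\end{proof}

The following result is local in nature. It is the only place where we need $s\neq0$.

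\begin{prop}\label{local}
Let $s\neq0$, and let $\hg$ be a finite-dimensional complex Lie algebra of holomorphic vector fields on $\CC^6\times U$ which contains $\pa_a,\pa_b,\pa_x$ and $\eta$. Then $\xi(z)=0$ for all $\xi\in\hg$.
\end{prop}

\begin{proof}
Suppose that $\xi\in\hg$ and $\xi(z)\not\equiv0$, and choose a point $p$ at which neither $\xi(z)$ nor $\Theta$ vanishes. Let $\varphi_r$ be the local flow of $\xi$, for $r\in\CC$ near $0$. Denote by $z(r),w(r),\Theta(r)$ the values of $z,w,\Theta$ at $\varphi_r(p)$. Then $\dot z(0)\neq0$.

Let $K$ be the field of germs at $r=0$ generated over $\CC$ by $r$ and the functions $e^{\mu r}$, $\mu\in\CC$. It is closed under differentiation. For $\chi\in\hg$, the vector
\[ \widehat\chi(r):=(\varphi_r^*\chi)(p)=(e^{r\ad\xi}\chi)(p) \]
has its components in $K$, because $\hg$ is finite-dimensional. Pulling back the expression \eqref{fields} for $\eta$, we obtain
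\[ \widehat\eta(r)=z(r)\,\widehat{\pa_a}(r)+w(r)\,\widehat{\pa_b}(r)+s\,\Theta(r)\,\widehat{\pa_x}(r). \]
The three vectors on the right are linearly independent and $s\neq 0$. By Cramer's rule, $z(r)$, $w(r)$ and $\Theta(r)$ belong to $K$. Therefore so does
\begin{equation}\label{logder}
\frac{\theta'}{\theta}(z(r))=\frac1{\dot z(r)}\left(\frac{\dot\Theta(r)}{\Theta(r)}-2\pi i\,\dot w(r)\right).
\end{equation}

The function $\theta'/\theta$ has period $1$ and decreases by $2\pi i$ under $z\mapsto z+\tau$. By the argument principle, $\theta$ has exactly one zero $z_0$ modulo $L$, and it is simple. Hence $(\theta'/\theta)'(z)+\wp(z-z_0)$ is constant, where $\wp$ is the Weierstrass function of $L$. Applying the operator $\dot z^{-1}\,\dif/\dif r$ to \eqref{logder} once and then twice, we find that
\[ P_1=\wp(z(r)-z_0)\in K,\qquad P_2=\wp'(z(r)-z_0)\in K, \]
and $P_1$ is not constant.

Only finitely many exponents $\mu$ are needed to write $P_1$ and $P_2$. If $\mu_1,\ldots,\mu_k$ is a $\ZZ$-basis of the group they generate, then
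\[ P_1,P_2\in\CC(r,e^{\mu_1r},\ldots,e^{\mu_kr}). \]
These $k+1$ generators are algebraically independent, since the functions $r^je^{\mu r}$ are linearly independent. Thus $(P_1,P_2)$ defines a non-constant rational map from $\CC^{k+1}$ to the Weierstrass cubic of $L$. Its restriction to a general line extends to a non-constant holomorphic map $\mathbb P^1\to\CC/L$, which is impossible.
\end{proof}

Now let $\kg$ be a finite-dimensional $\Gamma'$-invariant Lie algebra of holomorphic vector fields. The fields $\pa_a,\pa_b,\pa_x,\eta$ commute with each other, and they normalize $\kg$ by Proposition \ref{normal}. Hence $\hg=\kg+\operatorname{span}\{\pa_a,\pa_b,\pa_x,\eta\}$ is a finite-dimensional Lie algebra, to which Proposition \ref{local} applies. We arrive at the following statement.

\begin{thm}\label{algebras}
If $s\neq0$, every finite-dimensional complex Lie algebra of holomorphic vector fields on $\CC^6\times U$ which is invariant by a subgroup of finite index of $\Gamma_s$ is tangent to the hypersurfaces $z=\mathrm{const}$.
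\end{thm}

\subsection{Non-existence of locally homogeneous structures}

Besides locally homogeneous structures, we can deal with holomorphic rigid geometric structures in the sense of Gromov. These include holomorphic affine and projective connections, Riemannian metrics, and conformal structures in dimension at least three. The only property we need is that their local holomorphic Killing fields form a locally constant sheaf of finite-dimensional Lie algebras (\cite{No,Am,Gr}; see \cite[\S2]{BD1}).

\begin{thm}\label{main}
Let $s\neq0$, let $Y$ be a connected complex manifold (possibly a point), and let $M$ be a connected finite unramified cover of $X_s\times Y$. Then:
\begin{enumerate}
\item[(i)] $M$ has no holomorphic locally homogeneous structure. In particular, it has no flat holomorphic Cartan geometry.
\item[(ii)] Every local Killing field of a holomorphic rigid geometric structure on $M$ is tangent to the fibres of $M\to\CC/L$. In particular, no holomorphic affine connection on $M$ is locally homogeneous on a non-empty open set.
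\end{enumerate}
Consequently, for every $n\geq6$ there is a compact complex manifold of dimension $n$ with a holomorphic Riemannian metric, none of whose finite unramified covers has a holomorphic locally homogeneous structure.
\end{thm}

\begin{proof}
The universal cover of $M$ is $\widetilde M=\CC^6\times\widetilde Y$, and its deck group contains a subgroup $\Gamma'$ of finite index of $\Gamma_s$, acting on the first factor. We apply Theorem \ref{algebras} to the coordinate domains $U$ of $\widetilde Y$. It shows that every finite-dimensional Lie algebra of holomorphic vector fields on $\widetilde M$ which is invariant by the deck group annihilates $z$.

(i) A structure modelled on $G/H$ has a developing map $\widetilde M\to G/H$. This is a local biholomorphism, equivariant for a homomorphism from the deck group to $G$. The $(1,0)$-parts of the fundamental vector fields of $G$ span a finite-dimensional complex Lie algebra of holomorphic vector fields on $G/H$, which is $G$-invariant and spans every tangent space. Its pull-back to $\widetilde M$ is invariant by the deck group and does not annihilate $z$, a contradiction.

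(ii) A local Killing field of the lifted structure extends to the simply connected manifold $\widetilde M$. The global Killing fields form a finite-dimensional Lie algebra invariant by the deck group, so they annihilate $z$.

For the last assertion, take for $Y$ a complex torus of dimension $n-6$ with a constant metric, and use Theorem \ref{metric}.
\end{proof}

\begin{rems}
(i) The manifold $X_0$ is a quotient of $\CC^6$ by affine isometries. Thus arbitrarily small deformations of a complete flat manifold can keep a holomorphic Riemannian metric and lose every locally homogeneous structure.

\noindent (ii) Part (ii) of the theorem is sharp on $X_s$. By Proposition \ref{isom}, the fields $\zeta,\pa_a,\pa_b,\pa_x,\pa_y$ are Killing for $g_s$, and they span the tangent spaces to the fibres.

\noindent (iii) Applying the theorem to each factor of $(X_s)^k$, $s\neq 0$, we see that the orbits of the Killing algebra of any holomorphic rigid geometric structure on this manifold have codimension at least $k$.
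\end{rems}

\section{Explicit examples with non-zero first Chern class}

The group $\Gamma_s$ transforms the coframe of \S3 by constant matrices, so $TX_s$ has a flat holomorphic connection, which has torsion when $s\neq 0$. The tangent bundle of a parallelizable manifold is flat too. One could therefore hope that a holomorphic affine connection implies at least the flatness of the tangent bundle as a vector bundle. On a compact K\"ahler manifold it does force the real Chern classes to vanish (\cite{At}). We show here that both statements fail in general.

Let $C=\CC/\ZZ[i]$. The affine maps
\[ \gamma(z_1,z_2,w)=\bigl(z_1+j+ki,\ z_2+l,\ w+(k-l)z_1+l'\bigr),\qquad j,k\in\ZZ,\quad l,l'\in\ZZ[i], \]
form a group. The quotient $Q$ of $\CC^3$ by this group is a principal $C$-bundle over $C\times C$. It is a compact threefold, and $TQ$ is flat. The $1$-form $\kappa=\dif w+z_2\,\dif z_1$ satisfies
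\begin{equation}\label{kappa}
\gamma^*\kappa=\kappa+k\,\dif z_1.
\end{equation}

Consider the line bundle of degree one on $C$ whose sections are the functions with $f(z_1+1)=f(z_1)$ and $f(z_1+i)=e^{-2\pi iz_1}f(z_1)$. Let $\lca$ be its pull-back to $Q$ by $z_1$. The sections of $\lca$ satisfy $\gamma^*f=c_\gamma\,e^{-2\pi ikz_1}f$, for certain constants $c_\gamma$. By \eqref{kappa}, the form $\dif f+2\pi if\kappa$ obeys the same transformation rule. This formula therefore defines a holomorphic connection on $\lca$.

On the other hand, for $(j,k,l,l')=(1,0,0,0)$ and $(0,1,1,0)$ the map $\gamma$ is the translation by $(1,0,0)$ and by $(i,1,0)$, respectively. Hence $(r_1,r_2)\mapsto(r_1+ir_2,r_2,0)$ induces a map $\iota:\RR^2/\ZZ^2\to Q$ whose composition with $z_1$ is an orientation preserving diffeomorphism onto $C$. Thus $\iota^*\lca$ has degree one.

Let $Z$ be the quotient of the complement of the zero section in $\lca\oplus\lca$ by the group generated by multiplication by $2$. It is a compact complex manifold of dimension $5$, and $\pi:Z\to Q$ is a bundle of Hopf surfaces. The horizontal distribution of the connection on $\lca\oplus\lca$ is invariant by scalar multiplication, so there is a holomorphic splitting
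\[ TZ\cong\pi^*TQ\oplus(\pi^*\lca\otimes\mathcal F)\oplus(\pi^*\lca\otimes\mathcal F), \]
where $\mathcal F$ is a flat line bundle. Each summand has a holomorphic connection. Hence so does $TZ$, and subtracting half the torsion we obtain a torsion-free one. In real cohomology $c_1(Z)=2\pi^*c_1(\lca)$. A complex vector bundle of rank two over a real surface has a nowhere vanishing continuous section, so $\iota$ lifts to $Z$, and $c_1(Z)$ takes the value $2$ on the lifted torus.

A complex vector bundle with a flat connection has zero real Chern classes. Taking products with tori, and applying Theorem \ref{main} with $Y$ the product of $Z$ and a torus, we get our last result.

\begin{thm}\label{chern}
For every $n\geq5$ there is a compact complex manifold $M$ of dimension $n$ with a torsion-free holomorphic affine connection and with $c_1(M)\neq0$ in $H^2(M,\RR)$. In particular, the complex vector bundle $TM$ has no flat connection. For $n\geq11$, one can choose $M$ so that, in addition, it has no holomorphic locally homogeneous structure.
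\end{thm}

\section{Final comments and questions}

The two twists in the definition of $\delta$ have different roles. The term $s\Theta$ puts a theta function into the complex structure of $X_s$, and it is the source of the obstruction. The shear \eqref{shear}, which acts on the double, is what keeps a metric in existence: it changes $\psi_F$ by $\dif F$, and this cancels the change in $\dif x$.

We do not know the smallest dimension in which the uniformization problem has a negative answer. For connections the answer is positive up to dimension $2$ by \cite{IKO}, and for metrics up to dimension $3$ by \cite{DZ}. Our method does not decide the dimensions between these and $6$.

The manifolds $X_s$ are deformations of the flat manifold $X_0$. It is natural to ask whether every compact complex manifold with a holomorphic affine connection can be deformed, after passing to a finite cover, to one with a holomorphic locally homogeneous structure. By Theorem \ref{chern}, one cannot ask for this structure to be a flat affine one. We also note that $c_1$ vanishes in real cohomology in the presence of a holomorphic Riemannian metric, and we do not know whether the tangent bundle must be flat in that case.

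\end{document}
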